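\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\QQ}{\mathbf{Q}}
\newcommand{\Qb}{\overline{\QQ}}
\newcommand{\RR}{\mathbf{R}}
\newcommand{\CC}{\mathbf{C}}
\newcommand{\HH}{\mathbf{H}}
\newcommand{\EE}{\mathbf{E}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\ga}{\mathfrak{a}}
\newcommand{\gb}{\mathfrak{b}}
\newcommand{\gc}{\mathfrak{c}}
\newcommand{\gd}{\mathfrak{d}}
\newcommand{\gee}{\mathfrak{e}}
\newcommand{\gl}{\mathfrak{l}}
\newcommand{\gm}{\mathfrak{m}}
\newcommand{\gn}{\mathfrak{n}}
\newcommand{\gp}{\mathfrak{p}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\ord}{ord}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
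\newtheorem{pro}[thm]{Proposition}
\newtheorem*{cor*}{Corollary}
\theoremstyle{remark}
\newtheorem*{remarks*}{Remarks}

\title[Torsion over ring class towers]{On the uniform boundedness of torsion over ring class towers}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{11G05, 11G18, 11F67}

\begin{document}

\begin{abstract}
Let $K$ be an imaginary quadratic field, and let $K_\infty$ be the union of the ring class fields of $K$ whose conductor is supported on a given finite set of primes. By means of a nonvanishing theorem for twisted $L$-values which is uniform in the twist, we prove that the torsion of all elliptic curves defined over $K_\infty$ is uniformly bounded.
\end{abstract}

\maketitle

\section*{Introduction}

Mazur classified in \cite{mazur1} the torsion subgroups of elliptic curves over $\QQ$. After work of Manin \cite{manin} and Kamienny \cite{kamienny}, Merel \cite{merel} proved that the torsion of elliptic curves over a number field is bounded in terms of the degree. Over an infinite algebraic extension $F$ of $\QQ$, the uniform results we know of concern curves \emph{defined over $\QQ$}. They cover $F=\QQ^{\mathrm{ab}}$ \cite{chou}, the Galois extensions with finitely many roots of unity \cite[Thm 4.1]{dlns}, and the $\ZZ_p$-extensions of $\QQ$ and of quadratic fields \cite{cdkn,avci,li}. These results rest on the classification of rational isogenies. They do not apply to curves \emph{defined over $F$}, for which one has to control all the $F$-points of the modular curves $X_1(N)$. We solve this problem here for towers of ring class fields.

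Let $K \subset \CC$ be an imaginary quadratic field, with ring of integers $\OO$, discriminant $D$ and quadratic character $\varepsilon$. Let $S$ be a finite set of primes. The letter $c$ always denotes a positive integer whose prime factors lie in $S$. Let $K[c]$ be the ring class field of conductor $c$, and put $K_\infty = \bigcup_c K[c]$.

\begin{thm}\label{main}
There is a constant $B$, depending only on $K$ and $S$, such that every elliptic curve $E$ defined over $K_\infty$ satisfies $\# E(K_\infty)_{\mathrm{tors}} \leq B$.
\end{thm}

No condition is imposed on $K$ or on $S$. For $S=\{p\}$, the field $K_\infty$ contains the anticyclotomic $\ZZ_p$-extension of $K$, whence the following statement.

\begin{cor*}
For every imaginary quadratic field $K$ and every prime $p$, only finitely many groups occur as torsion subgroups of elliptic curves defined over the anticyclotomic $\ZZ_p$-extension of $K$.
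\end{cor*}

\begin{remarks*}
\begin{enumerate}
\item Each group $E(K_\infty)_{\mathrm{tors}}$ is finite for a simple reason: inert primes outside $S$ split completely in $K_\infty/K$. This property alone gives no uniformity. Over the field of totally $p$-adic numbers, every $X_1(N)$ has infinitely many points \cite{moretbailly}.
\item There is no analogue of Theorem \ref{main} for isogenies. If the prime $N \notin S$ splits in $K$, then $X_0(N)$ has Heegner points over every $K[c]$. For such $N$, the central values of all weight $2$ newforms on $\Gamma_0(N)$, twisted by any character of $\Gal(K[c]/K)$, vanish because of the sign. This is why we work with forms of nontrivial character.
\end{enumerate}
\end{remarks*}

The main step towards Theorem \ref{main} is the following estimate. We write $L(f,\chi)$ for the central value of the $L$-function of $f$ over $K$ twisted by $\chi$, and $w_f=(4\pi\langle f,f\rangle)^{-1}$ for the Petersson weight. Given $r \geq 1$ and a character $\chi$ of order $n$, the symbol $\EE_j$ denotes the average over the $j \in (\ZZ/nr\ZZ)^\times$ such that $j \equiv 1 \bmod r$.

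\begin{thm}\label{moment}
Let $N$ be a prime which is large enough in terms of $K$ and $S$. Let $\psi$ be an even Dirichlet character modulo $N$ whose order $r$ is either $4$ or an odd prime. For every $c$ and every ring class character $\chi$ of conductor $c$, we have
\begin{equation}\label{moment formula}
\sum_f w_f \, \EE_j L(f,\chi^j) = L^{(c)}(1,\varepsilon\psi) + O(N^{-1/21}).
\end{equation}
Here $f$ runs through the newforms in $S_2(N,\psi)$, the Euler factors at $c$ are removed from $L^{(c)}$, and the implied constant depends only on $K$ and $S$.
\end{thm}

It is essential that there be no relation between $N$ and $c$. Earlier results lie at the two extremes. When $N$ is large compared with the conductor of the twist, such averages are given by the Petersson formula or by exact formulas \cite{nelson}, and Ellenberg \cite{ellenberg} used the former to produce twisted quotients of rank zero. When $f$ is fixed and self-dual and $c$ tends to infinity, one has the nonvanishing theorems of Vatsal \cite{vatsal} and Cornut \cite{cornut}, whose proofs use Ratner's theorem and give no uniformity in $f$.

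We follow Rohrlich \cite{rohrlich} in averaging over Galois conjugates of $\chi$. After base change to $K$, the left-hand side of (\ref{moment formula}) becomes an average of integrals of a single harmonic $1$-form along geodesics of hyperbolic $3$-space. We show that this form is small away from the cusps, and that the geodesics rarely go near the cusps. This is not yet enough, since the relevant part of each geodesic has length about $2\log c+\log N$. A sieve bound disposes of all of it except a part of length $O(\log N)$.

In \S 1 we collect what we need about $L(f,\chi)$. In \S 2 we show that a point of large prime order forces all the terms in (\ref{moment formula}) to vanish, for some $\chi$. The sieve bound is proved in \S 3. We set up the geometric interpretation in \S 4 and bound the harmonic form in \S 5. The two theorems are proved in \S 6, and a few questions are raised at the end.

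Implied constants may always depend on $K$ and $S$. We put $e(x)=e^{2i\pi x}$, and we write $|\ga|$ for the norm of an ideal $\ga$ and $d(\cdot)$ for the number of divisors.

\section{The central values $L(f,\chi)$}

Let $G_c=\Gal(K[c]/K)$. This is the group of ideals prime to $c$, modulo the principal ideals having a generator congruent to a rational integer modulo $c$. An ideal $\ga$ is \emph{ambiguous} if $\ga=\overline{\ga}$. The class in $G_c$ of an ambiguous ideal has order at most $2$.

\begin{lem}\label{orbit}
The primes dividing one of the integers $\# G_c$ form a finite set $T$. For each $M\geq 1$, the number of $\sigma \in G_c$ with $\sigma^M=1$ is bounded independently of $c$. Given $r$, there is an integer $M$, depending only on $K$, $S$ and the valuations of $r$ at the primes of $T$, such that for every $\chi$ of conductor $c$ and every $\sigma \in G_c$,
\[
\EE_j \chi^j(\sigma) \neq 0 \quad \Longrightarrow \quad \sigma^M=1 .
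\]
\end{lem}

\begin{proof}
The group $G_c$ is an extension of the class group by a quotient of $\prod_{p \in S} \OO_p^\times/\ZZ_p^\times$. The $p$-th factor has an open subgroup isomorphic to $\ZZ_p$, in which the image of $1+p^n\OO_p$ is $p^{n-n_0}\ZZ_p$ for large $n$. This gives the first two assertions. It also shows that $\#G_c \ll c$ and that $\chi$ has order $\gg c$, so that the kernel of $\chi$ has bounded order. Finally, suppose that the order of $\chi(\sigma)$ has valuation greater than $\max(1,\ord_p r)$ at some prime $p$. Then the set of the $\chi^j(\sigma)$ is stable under multiplication by $\mu_p$, and the average is zero.
\end{proof}

Fix integral ideals $\gb$, prime to $S$, which represent the ideal classes, the trivial class being represented by $\OO$. On $\gb$ we have the primitive quadratic form $Q(\xi)=|\xi|^2/|\gb|$ of discriminant $D$. Every $\sigma \in G_c$ is the class of an ideal $\eta_\sigma \gb_\sigma^{-1}$, where $\gb_\sigma$ is one of these representatives and $\eta_\sigma \in \gb_\sigma$ is prime to $c$. Put
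\[
\Lambda_\sigma = \ZZ \eta_\sigma + c\,\gb_\sigma .
\]
The integral ideals in the class $\sigma$ are the $\xi\gb_\sigma^{-1}$ with $\xi \in \Lambda_\sigma$ prime to $c$. The form $Q$ on $\Lambda_\sigma$ is primitive of discriminant $Dc^2$.

Throughout the article, \emph{$f$ is a newform of weight $2$ whose level $N$ is a power of a prime $\ell$, and whose character $\psi$ is primitive modulo $N$}. The character $\psi$ is even. The inertial type of $f$ at $\ell$ is $1 \oplus \psi$. Hence a twist $f \otimes \gamma$ can be a Galois conjugate of $f$ only if $\gamma \in \{1,\overline{\psi}\}$. In particular $f$ does not have complex multiplication.

Put $\lambda_f(n)=a_n(f)/\sqrt{n}$. Let $\Pi$ be the base change of $f$ to $K$ \cite{langlands}, which is cuspidal, and write
\[
L(s,\Pi)=\sum_\ga \lambda_f(\ga)|\ga|^{-s}, \qquad L(s,\Pi \otimes \chi)=\sum_\ga a_\chi(\ga)|\ga|^{-s}.
\]
Thus $L(f,\chi)=L(\frac12,\Pi \otimes \chi)$. We have $|a_\chi(\ga)| \leq d(\ga)$, and $a_\chi=\lambda_f\chi$ if $\ell \nmid c$. If $\ell \nmid D$, a comparison of Euler factors gives
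\begin{equation}\label{base change}
\lambda_f(\ga)=\sum_{d \geq 1,\ \ga \subset d\OO} \varepsilon\psi(d)\, \lambda_f(|\ga|/d^2).
\end{equation}
Note that $L(f,\overline{\chi})=L(f,\chi)$, and that $L(\overline{f},\chi)$ is the complex conjugate of $L(f,\chi)$.

Let $V(u)=uK_1(u)$, where $K_1$ is the Bessel function. It decreases from $V(0)=1$ and decays exponentially, and $V(2\sqrt{x})$ has Mellin transform $\Gamma(1+s)^2/s$. For $v>0$ put
\[
A(f,\chi;v)=\sum_\ga a_\chi(\ga)|\ga|^{-1/2}\, V(4\pi v|\ga|^{1/2}).
\]
Let $C$ be $D^2$ times the norm of the conductor of $\Pi \otimes \chi$, and let $W(f,\chi)$ be the root number. The approximate functional equation \cite[Thm 5.3]{ik} reads
\begin{equation}\label{afe}
L(f,\chi)=A(f,\chi;v)+W(f,\chi)\overline{A(f,\chi;v^*)}, \qquad vv^*=C^{-1/2}.
\end{equation}
The representation $\Pi$ is unramified outside $\ell$, and the root number of $\chi$ has square $1$ because $L(s,\chi)=L(s,\overline{\chi})$. In terms of local constants we thus have
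\begin{equation}\label{root}
W(f,\chi)=W_0(f,c) \prod_{\gl \mid \ell} \frac{W(\Pi_\gl \otimes \chi_\gl)}{W(\chi_\gl)^2},
\end{equation}
where $W_0$ depends only on $f$ and on the conductor $c$ of $\chi$. If $\ell \nmid cD$, then $C^{1/2}=|D|Nc^2$, and $W(f,\chi)$ depends only on $f$ and $c$, since $\chi(N\OO)=1$.

\begin{lem}\label{ambiguous}
Let $\gm$ be a nonzero ideal of $\OO$. There is a number $Z(\gm)$, depending on $f$ and $\chi$, such that for all $v>0$,
\[
\sum_{\ga\gm \ \mathrm{ambiguous}} a_\chi(\ga)|\ga|^{-1/2}\, V(4\pi v|\ga|^{1/2}) = Z(\gm)+O_\gm(N^{O(1)}v^{1/4}).
\]
For fixed $f$, the numbers $|Z(\OO)|$ have a positive lower bound independent of $\chi$. If $p=\gp\overline{\gp}$ is a split prime not dividing $cN|\gm|$, then
\begin{equation}\label{twisted Z}
Z(\gm\overline{\gp})=\chi(\gp)\, b_p\, Z(\gm), \qquad b_p=\frac{\lambda_f(p)p^{-1/2}}{1+\psi(p)p^{-1}}.
\end{equation}
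\end{lem}

\begin{proof}
The series $\sum a_\chi(\ga)|\ga|^{-s}$, restricted to the $\ga$ such that $\ga\gm$ is ambiguous, has an Euler product over the rational primes. For $p \nmid N$, let $R_p(x)^{-1}$ be the Euler factor of $\Sym^2 f$. We have
\[
\sum_{n \geq 0} \lambda_f(p^n)^2x^n=\frac{1+\psi(p)x}{R_p(x)}, \qquad \sum_{n \geq 0} \lambda_f(p^{n+1})\lambda_f(p^n)x^n=\frac{\lambda_f(p)}{R_p(x)},
\]
and the Euler factor of $\Pi$ at an inert prime is $(1-\psi(p)x)/R_p(x)$, with $x=p^{-2s}$. So our series is equal to
\[
L(2s,\Sym^2 f)\,L(2s,\varepsilon\psi)/L(4s,\psi^2)
\]
up to factors at the primes dividing $cDN|\gm|$. These factors are holomorphic and bounded for $\Re(s) \geq 3/8$. The numerator is entire \cite{gj}. Mellin inversion and the convexity bound on $\Re(s)=3/8$ give the estimate, $Z(\gm)$ being the value of the series at $s=\frac12$. Formula (\ref{twisted Z}) follows from the two identities above.

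The numerator does not vanish at $s=\frac12$. For $\gm=\OO$, the factor of our series at a nonsplit prime is the local factor of $\Pi \otimes \chi$. At a split prime $p \mid cN$, it is a geometric series whose ratio has modulus at most $1/p$ at $s=\frac12$. This gives the lower bound.
\end{proof}

The link with rational points is provided by Euler systems. For elliptic curves, the next statement is due to Bertolini, Darmon and Rotger \cite{bdr}. We deduce it from the work of Kato and of Kings, Loeffler and Zerbes.

\begin{pro}\label{euler}
Assume that $J_1(N)(K[c]) \otimes \Qb$ contains a nonzero vector on which the Hecke operators prime to $N$ act as on $f$, and on which $G_c$ acts by $\chi$ or $\overline{\chi}$. Then $L(f^\sigma,\chi^\sigma)=0$ for every $\sigma \in \Gal(\Qb/\QQ)$.
\end{pro}

\begin{proof}
Letting $\sigma$ act on the coefficients, we may assume $\sigma=1$. Let $\rho$ be the representation of $\Gal(\Qb/\QQ)$ induced by $\chi$. If $\chi^2=1$, then $\rho$ is a sum of two Dirichlet characters $\gamma$. By \cite[Thm 14.2]{kato}, the $(f,\gamma)$-part of the Mordell--Weil group has rank zero when the corresponding central value is nonzero, which proves the claim.

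Otherwise $\rho$ is odd and irreducible, and comes from a newform of weight $1$. We use the main result of \cite[\S 11]{klz}, in weights $2$ and $1$. Let $\mathfrak{P}$ be a prime of the coefficient field above a prime $p \geq 5$ which does not divide the levels, and let $\mathcal{T}$ be the $\mathfrak{P}$-adic lattice in $\rho_f \otimes \rho$. Assume that:
\begin{enumerate}
\item[(a)] $f$ is ordinary at $\mathfrak{P}$, and the eigenvalues of $\rho(\mathrm{Frob}_p)$ are distinct modulo $\mathfrak{P}$;
\item[(b)] the group $\Gal(\Qb/\QQ(\mu_{p^\infty}))$ acts irreducibly on $\mathcal{T}/\mathfrak{P}\mathcal{T}$, contains an element acting by $-1$, and contains an element $\tau$ such that $\mathcal{T}/(\tau-1)\mathcal{T}$ is free of rank $1$.
\end{enumerate}
Then $L(f,\chi) \neq 0$ implies that the Bloch--Kato Selmer group of $\rho_f \otimes \rho$ is zero. (There are no exceptional zeros, as the weights differ.) Our vector would give a nonzero class in this group by the Kummer map. So it suffices to find such a $\mathfrak{P}$.

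The primes $p$ which split in $K$ and satisfy $\chi(\gp)^2 \neq 1$ have positive density, and $a_p(f) \neq 0$ outside a set of density zero \cite{serre}. Take a large $p$ with these properties. The conjugates of $a_p(f)$ have modulus less than $p$, and $p$ is unramified in $\QQ(f)$. Hence $a_p(f)$ is a unit at some $\mathfrak{P}\mid p$, and (a) holds.

By the theorem of Momose and Ribet \cite[\S 2.2]{loeffler}, the elements of $\ker \psi$ which fix $\mu_{p^\infty}$ have image $\SL_2(R)$ under $\rho_f$, where $R$ is the ring of integers of a $p$-adic field. This group is perfect, so it is already the image of the subgroup fixing the solvable extension $K[c](\mu_{Np^\infty})$. The first two conditions of (b) follow. For the third, we argue as in \cite[\S 4]{loeffler}. Choose $\tau$ trivial on $\mu_{p^\infty}$ and equal to complex conjugation on $K[c](\mu_N)$. Since $\psi$ is even, we can adjust $\tau$ so that $\rho_f(\tau)=\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$. As $\rho(\tau)$ has eigenvalues $1$ and $-1$, this element is as required.
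\end{proof}

\section{Torsion points and vanishing of central values}

Fix an odd prime $p_0 \notin S \cup T$ which is inert in $K$, and an embedding $\Qb \hookrightarrow \Qb_{p_0}$. Since $p_0$ splits completely in $K_\infty/K$, the field $K_\infty$ is contained in the unramified quadratic extension $K_{p_0}$ of $\QQ_{p_0}$. The following argument is a version of Mazur's formal immersion argument \cite{mazur2} in which the characters of $G_c$ are separated.

\begin{pro}\label{vanishing}
Let $N>(p_0+1)^2$ be a prime, and assume that some elliptic curve over $K_\infty$ has a rational point of order $N$. Let $\psi$ be an even character modulo $N$ of order $r>1$. Then there is a character $\chi$ of some $G_c$ such that $L(f,\chi^j)=0$ for every newform $f \in S_2(N,\psi)$ and every $j \equiv 1 \bmod r$ prime to the order of $\chi$.
\end{pro}

\begin{proof}
Let $(E,P)$ be the curve and the point, defined over $K[c]$. We use the model of $X_1(N)$ classifying embeddings of $\mu_N$, in which the cusp $\infty$ is rational. Let $x \in X_1(N)(K[c])$ be the point given by $\mu_N \cong E[N]/\langle P\rangle \subset E/\langle P\rangle$.

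Let $\tau \in G_c$, and consider the N\'eron model of $E^\tau$ over $K_{p_0}$. The identity component of its special fibre has at most $(p_0+1)^2$ rational points, so that $P^\tau$ has order $N>4$ in the component group. Hence $E^\tau$ is a Tate curve $\mathbf{G}_m/q_\tau^{N\ZZ}$ in which $q_\tau$ generates $\langle P^\tau\rangle$, with $q_\tau \in K_{p_0}^\times$ of positive valuation. This means that $x^\tau=\langle b_\tau\rangle z_\tau$, where $\langle b_\tau\rangle$ is a diamond operator and $z_\tau$ is the point with parameter $q_\tau$ in the residue disc of $\infty$.

Let $i \geq 1$ be the smallest valuation of the $q_\tau$. Since $p_0 \nmid \#G_c$, Fourier inversion gives a character $\chi$ of $G_c$ such that
\[
\sum_{\tau \in G_c} \chi(\tau)\psi(b_\tau)q_\tau \quad \text{has valuation exactly } i.
\]
Now let $f$ be any newform in $S_2(N,\psi)$, and let $\log_f : J_1(N)(K_{p_0}) \to \Qb_{p_0}$ be the logarithm attached to the differential $f\,dq/q$. Cuspidal divisors of degree zero are torsion, so that
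\[
\log_f(x^\tau-\infty)=\psi(b_\tau)\sum_{n \geq 1} \frac{a_n(f)}{n}q_\tau^n .
\]
As $p_0 \geq 3$, the terms with $n \geq 2$ have valuation at least $i+1$. Therefore $\sum_\tau \chi(\tau)\log_f(x^\tau-\infty) \neq 0$. The algebra generated by $G_c$ and the Hecke operators prime to $N$ is commutative and acts semisimply on $J_1(N)(K[c]) \otimes \Qb$, so the hypothesis of Prop.~\ref{euler} holds for $(f,\chi)$.

The character $\chi$ does not depend on $f$. The automorphisms of $\Qb$ fixing $\mu_r$ permute the newforms in $S_2(N,\psi)$, and they carry $\chi$ to all the $\chi^j$. The result follows.
\end{proof}

\section{A sieve bound}

The bound of this section rests on the fact that $|\lambda_f(p)|$ is on average smaller than $1$. This way of using the sieve is due to Holowinsky \cite{holowinsky}. It was applied to values of binary quadratic forms and to lattices in \cite{khayutin,blomermichel}.

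Let $S'$ be a finite set of primes containing $S$ and the prime factors of $2D$. Let $F$ be the multiplicative function such that $F(p)=|\lambda_f(p)|$ for $p \notin S'$, and $F(p^i)=(i+1)^2$ for all other prime powers. We have $|a_\chi(\ga)| \leq F(|\ga|)$.

\begin{pro}\label{sieve}
Let $M \geq 1$. There is $\delta>0$ such that for all $f$, all $c \geq 3$ and all $v \geq c^{-2}$,
\[
\sum_\ga F(|\ga|)\,|\ga|^{-1/2}\, V(4\pi v|\ga|^{1/2}) \ll_{M,S'} \frac{N^{O(1)}}{cv(\log c)^{1/20}}+c^{-\delta},
\]
where $\ga$ runs through the non-ambiguous integral ideals, prime to $c$, whose class $\sigma \in G_c$ satisfies $\sigma^M=1$.
\end{pro}

\begin{proof}
We first claim that
\begin{equation}\label{primes}
\sum_{p \leq c} \frac{(1+\varepsilon(p))(|\lambda_f(p)|-1)}{p} \leq -\frac{1}{18}\log\log c+O(\log N).
\end{equation}
Up to $O(1)$, the left-hand side is $\sum_{|\gp| \leq c}(|\lambda_f(\gp)|-1)/|\gp|$. Put $t_\gp=|\lambda_f(\gp)|^2-1$. Since $|\lambda_f(\gp)| \leq 2$, we have $|\lambda_f(\gp)|-1 \leq t_\gp/2-t_\gp^2/18$. For $\gp \nmid \ell$, the number $t_\gp$ is the Hecke eigenvalue of $\Ad \Pi$, which is cuspidal on $\GL_3/K$ because $f$ has no complex multiplication \cite{gj}. With $s=1+1/\log c$, we get
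\begin{align*}
\sum_{|\gp| \leq c} t_\gp/|\gp| &= \log |L(s,\Ad \Pi)|+O(1),\\
\sum_{|\gp| \leq c} t_\gp^2/|\gp| &= \log |L(s,\Ad \Pi \times \Ad \Pi)|+O(1).
\end{align*}
The first sum is at most $O(\log N)$ by convexity. The second $L$-function has residue at least $N^{-O(1)}$ at $s=1$ \cite[Thm 3]{brumley}, and its regular part near $1$ is at most $N^{O(1)}$. So the second sum is at least $\log\log c-O(\log N)$ when $\log c$ exceeds a suitable power of $N$. This also holds otherwise, since the sum is nonnegative. This proves (\ref{primes}).

By Lemma \ref{orbit} we may fix $\sigma$. The ideals of norm greater than $c^5$ are negligible. By dyadic summation it is enough to show that for $X \leq c^5$,
\begin{equation}\label{partial}
\sum_{|\ga| \leq X} F(|\ga|) \ll \frac{N^{O(1)}X}{c(\log c)^{1/20}}+X^{1/2}c^{-2\delta}.
\end{equation}
Let $(\xi_1,\xi_2)$ be a reduced basis of $\Lambda_\sigma$, and put $a=Q(\xi_1) \ll c$. We write $\ga=(x\xi_1+y\xi_2)\gb_\sigma^{-1}$, with $|x| \ll \sqrt{X/a}$ and $|y| \ll \sqrt{Xa}/c$.

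If there are terms with $y=0$, then $\xi_1\gb_\sigma^{-1}$ is a non-ambiguous ideal in the class $\sigma$. Its $M$-th power is generated by an element of $\ZZ+c\OO$ which is not in $\ZZ$, so that $a^M \gg c^2$. These terms contribute $\ll X^{1/2}c^{-1/M+o(1)}$.

There are $O(X/c)$ terms with $y \neq 0$. If $X \leq c^{3/2}$, they contribute $\ll X^{1/2}c^{-1/4+o(1)}$. Assume now $X>c^{3/2}$, so that $\sqrt{X/a} \gg c^{1/4}$. We use Henriot's bound \cite[Cor.~2]{henriot}. Let $P \in \ZZ[x]$ be a primitive irreducible quadratic polynomial, with discriminant $\Delta$ and with $\varrho(p)$ roots modulo $p$. If its coefficients are $x_0^{O(1)}$ and $0 \leq G \leq d^2$ is multiplicative, then
\[
\sum_{x_0<x \leq 2x_0} G(|P(x)|) \ll x_0 \prod_{p \mid \Delta}\Bigl(1+\frac1p\Bigr)^{O(1)} \exp\Bigl(\sum_{p \leq x_0} \frac{\varrho(p)(G(p)-1)}{p}\Bigr).
\]
Fix $y \neq 0$ and write $Q(x\xi_1+y\xi_2)=gP(x)$ with $P$ primitive. The integer $g$ divides $\gcd(a,y^2)$, and $P$ has discriminant $Dc^2y^2/g^2$. We have $F(gn) \leq d(g)^2G(n)$, where $G$ is obtained from $F$ by putting $G(p)=4$ for $p \mid y$. Moreover $\varrho(p)=1+\varepsilon(p)$ and $G(p)=|\lambda_f(p)|$, unless $p \in S'$ or $p \mid ay$. The latter primes affect the bound by a factor $(\log\log c)^{O(1)}$. After translating $x$ we may take $x_0 \asymp \sqrt{X/a}$, and (\ref{primes}) shows that the sum over $x$ is
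\[
\ll d(\gcd(a,y^2))^2\, \sqrt{X/a}\; N^{O(1)}(\log c)^{-1/19}.
\]
The function $y \mapsto d(\gcd(a,y^2))^2$ is the convolution of $1$ with a nonnegative multiplicative function. Its sum over $1 \leq y \leq Y$ is therefore at most $Y\prod_{p \mid a}(1+O(1/p)) \ll Y(\log\log c)^{O(1)}$. This gives (\ref{partial}).
\end{proof}

\section{Base change and hyperbolic space}

In this section and the next one, $N$ is a large prime and $\gb$ is one of our class representatives. Let $\HH=\CC \times \RR_{>0}$, with the metric $(|dz|^2+dy^2)/y^2$. We write $\|\cdot\|$ for the pointwise norm of a $1$-form. For $x=(z,y)$, we put $Nx=(Nz,Ny)$.

Let $\beta=(|D||\gb|)^{1/2}$ and $\langle \xi,z\rangle=\Tr(\xi\overline{z}/\sqrt{D})/|\gb|$. This alternating form is unimodular on $\gb$. Consider the harmonic function
\[
P_f(z,y)=\sum_{\xi \in \gb,\ \xi \neq 0} \frac{\lambda_f(\xi\gb^{-1})}{Q(\xi)^{1/2}}\, V\bigl(4\pi Q(\xi)^{1/2}y/\beta\bigr)\, e(\langle \xi,z\rangle).
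\]
Up to a constant independent of $f$, the form $dP_f$ is the Fourier expansion of the new vector of $\Pi$ on the component indexed by $\gb$ \cite[\S 6]{hida}. In particular it is invariant under the principal congruence subgroup of level $N|\gb|$ of $\SL_2(\OO)$.

The next lemma expresses $A(f,\chi;v)$ in terms of values of these functions at height $y=\beta v$.

\begin{lem}\label{period}
Let $g$ be a rapidly decreasing function on the nonzero ideals of $\OO$, and put $g_\gb(z)=\sum_{\xi \in \gb,\, \xi \neq 0} g(\xi\gb^{-1})e(\langle\xi,z\rangle)$. Let $u_c$ be the number of units of $\ZZ+c\OO$. For $\chi$ of conductor $c$, we have
\[
\sum_{(\ga,c)=1} \chi(\ga)g(\ga)=\frac{1}{u_c}\sum_{\sigma \in G_c} \chi(\sigma) \cdot \frac1c \sum_{t \bmod c} g_{\gb_\sigma}(t\eta_\sigma/c).
\]
\end{lem}

\begin{proof}
The average over $t$ restricts the sum to $\xi \in \Lambda_\sigma$. The terms with $\xi$ prime to $c$ give the left-hand side. To treat the others, replace the sum over $\sigma$ by a sum over $\gb$ and over all $\eta \in \gb/c\gb$ prime to $c$, which counts every $\sigma$ equally often. Suppose that $\xi \equiv t\eta \bmod c\gb$ and that a prime $p$ divides both $t$ and $c$. The set of $\eta'$ such that $\xi \in \ZZ\eta'+c\gb$ is then stable under the group of $u \in (\OO/c\OO)^\times$ with $u \equiv 1 \bmod c/p$. Since $\chi$ is nontrivial on this group, $\xi$ contributes zero.
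\end{proof}

The \emph{height} of $x=(z,y)$ is
\[
\hgt(x)=\max_{(\gamma:\delta) \in \mathbf{P}^1(K)} \frac{|\gamma\OO+\delta\OO| \cdot y}{|\gamma z+\delta|^2+|\gamma|^2y^2}.
\]
We recall some facts from reduction theory \cite[Ch.~7]{egm}. The height is invariant under $\SL_2(\OO)$, and satisfies $\hgt(x) \gg 1$ and $\hgt(x) \geq y$. At most one of the quotients above exceeds $1$. There is a finite subset $\Sigma \subset \SL_2(K)$ such that every $x$ is carried by an element of $\Sigma \cdot \SL_2(\OO)$ to a point $(z',y')$ with $|z'| \ll 1$ and $y' \asymp \hgt(x)$. It is also clear that
\begin{equation}\label{lipschitz}
\hgt(z,y) \leq \max(y/y_1,y_1/y)\hgt(z,y_1).
\end{equation}

\begin{lem}\label{cusp}
We have $\|dP_f(x)\| \ll N^{1+o(1)}/\hgt(Nx)$.
\end{lem}

\begin{proof}
Choose $\gamma \in \Sigma \cdot \SL_2(\OO)$ carrying $Nx$ to $(z',y')$ as above. Then $\|dP_f(x)\|$ is, up to a constant, the norm of the adelic new vector at a point with archimedean part $(z',y')$ and finite part $\gamma\left(\begin{smallmatrix}Nb&0\\0&1\end{smallmatrix}\right)$, where $b$ is an id\`ele generating $\gb$. We bound its Whittaker expansion, indexed by $\alpha \in K^\times$, term by term.

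The archimedean factor is $\ll |\alpha|y'\exp(-|\alpha|y')$. At the primes not dividing $N$, the representation is unramified and tempered, and the finite part lies in a fixed compact set. At $\gp \mid N$, the representation is a principal series of conductor $\gp$, and $\gamma \in \GL_2(\OO_\gp)$. By the Bruhat decomposition modulo $\gp$, the local factor has the same modulus as the new Whittaker function at
\[
\begin{pmatrix}\alpha N&0\\0&1\end{pmatrix} \qquad \text{or at} \qquad \begin{pmatrix}\alpha&0\\0&1\end{pmatrix}\begin{pmatrix}0&1\\N&0\end{pmatrix},
\]
the choice depending only on $\gamma$. In the first case this modulus is $|\alpha N|_\gp^{1/2}$ if $\alpha N \in \OO_\gp$, and $0$ otherwise. In the second case, by the Atkin--Lehner relation, it is $|\alpha|_\gp^{1/2}$ if $\alpha \in \OO_\gp$, and $0$ otherwise. So there are an ideal $\gn$ dividing $N$ and a fixed fractional ideal $\gc$ such that
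\[
\|dP_f(x)\| \ll \sum_{\alpha \in \gn^{-1}\gc,\ \alpha \neq 0} \frac{d(\alpha\gn\gc^{-1})}{|\alpha|\,|\gn|^{1/2}}\,|\alpha|y'e^{-|\alpha|y'} \ll \frac{|\gn|^{1/2}N^{o(1)}}{y'}.
\]
As $|\gn| \leq N^2$, the lemma follows.
\end{proof}

The points of Lemma \ref{period} do not accumulate in the cusps. We prove this by adapting the nondivergence argument of Margulis and Dani (see \cite{km}). It is important that no factor $\log c$ appears.

\begin{lem}\label{nondivergence}
Let $\theta \in \OO$ be prime to $c$. For $c^{-2} \leq y \leq 1$, we have
\[
\frac1c\sum_{t \bmod c} \hgt(t\theta/c,y)^{2/5} \ll 1 .
\]
\end{lem}

\begin{proof}
In the definition of the height, substitute $\alpha=\gamma t\theta+c\delta$. For $l=(\gamma:\alpha) \in \mathbf{P}^1(K)$, put $\gd=\gamma\OO+\alpha\OO$ and
\[
\ga_l(t)=c\OO+(\alpha-t\theta\gamma)\gd^{-1}, \qquad A_l=\frac{|\gd|}{|\alpha|^2/y+c^2y|\gamma|^2}.
\]
Then $\hgt(t\theta/c,y)=\max_l A_l|\ga_l(t)|$, and at most one of these numbers exceeds $1$. The assumption on $y$ gives $A_l \leq 1$.

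Choose a chain of divisors $1=c_0 \mid c_1 \mid \dots \mid c_n=c$ with prime quotients. Suppose that the height at $t$ exceeds $1$, and that it is attained at $l$. Let $i$ be minimal such that the ideal $\ga=\ga_l(t)+c_i\OO$ satisfies $A_l|\ga|>1$. Then $i \geq 1$, and $A_l|\ga| \ll 1$ by minimality. For $k \leq i$, the ideal $\ga_l(t)+c_k\OO$ depends only on $t$ modulo $c_i$. So every element of the class $U=t+c_i\ZZ/c\ZZ$ gives the same $l$, $i$ and $\ga$. Hence the classes $U$ obtained in this way partition the set of $t$ of height greater than $1$.

For $t' \in U$, write $\ga_l(t')=\ga\gee$, where $\gee$ divides $c/c_i$. The height at $t'$ is $\ll |\gee|$. Suppose that $t'$ and $t''$ give the same $\gee$. The ideal $\ga\gee$ divides $(t'-t'')\theta\gamma\gd^{-1}$ and is prime to $\theta\gamma\gd^{-1}$. At the primes dividing $\gee$, the ideals $\ga$ and $c_i\OO$ have the same valuation. Thus $(t'-t'')/c_i$ lies in $\gee \cap \ZZ$, which has index at least $|\gee|^{1/2}$ in $\ZZ$. Each $\gee$ therefore occurs for a proportion at most $|\gee|^{-1/2}$ of $U$. The average over $U$ is $\ll \sum_\gee |\gee|^{2/5-1/2}$, and this is bounded because $\gee$ is supported above $S$.
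\end{proof}

\section{A bound for the averaged form}

Let $\psi$ be a nontrivial even character modulo $N$. All forms in $S_2(N,\psi)$ are new, and the Petersson formula \cite[Ch.~14]{ik} gives
\[
\sum_f w_f\lambda_f(n)=\mathbf{1}_{n=1}-2\pi\sum_{N \mid m} \frac{S(n;m)}{m}J_1\Bigl(\frac{4\pi\sqrt{n}}{m}\Bigr),
\]
where $S(n;m)=\sum_{x \in (\ZZ/m\ZZ)^\times}\overline{\psi}(x)e((nx+x^{-1})/m)$. Weil's bound \cite[Thm 9.2]{knightlyli} implies $S(n;m) \ll N^{1/2}m^{2/3}$. In particular $\sum_f w_f \ll 1$. Put $\Phi=\sum_f w_fP_f$. Using (\ref{base change}), we obtain $\Phi=\Phi_0-2\pi\sum_{N \mid m}\Phi_m$, with $m \geq 1$ and
\begin{align*}
\Phi_m(z,y)&=\sum_{\xi \in \gb,\ \xi \neq 0} T_m(\xi)\,\frac{J_1(4\pi Q(\xi)^{1/2}/m)}{mQ(\xi)^{1/2}}\,V\bigl(4\pi Q(\xi)^{1/2}y/\beta\bigr)\,e(\langle\xi,z\rangle),\\
T_m(\xi)&=\sum_{d \mid m,\ N \nmid d,\ \xi \in d\gb} d\,\varepsilon\psi(d)\,S(Q(\xi/d);m/d).
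\end{align*}
The diagonal term $\Phi_0$ is zero unless $\gb=\OO$, in which case
\[
\Phi_0(z,y)=\sum_{u \in \OO^\times}\sum_{d \geq 1}\frac{\varepsilon\psi(d)}{d}\,V(4\pi dy/\beta)\,e(d\langle u,z\rangle).
\]

Let $(\xi,\nu)=\Tr(\xi\overline{\nu})/|\gb|$ be the bilinear form attached to $Q$, and let $\gb^*=\gb/\sqrt{D}$ be the dual lattice. The function $T_m$ is periodic modulo $m\gb$, so we may write
\[
T_m(\xi)=\sum_{\nu \in \gb^*/m\gb^*}\kappa_m(\nu)\,e((\xi,\nu)/m).
\]
The following computation is a variant of the identity behind Zagier's kernel for the Doi--Naganuma lifting \cite{zagier}. The saving $N^{-1/2}$ comes from the fact that $\psi$ is nontrivial.

\begin{lem}\label{kappa}
We have $\kappa_m(\nu) \ll N^{-1/2}$. Moreover $\kappa_m(\nu)=0$ unless $m/N$ divides the integer $4D(Q(\nu)-1)$.
\end{lem}

\begin{proof}
For a power $n$ of a prime $p$, put
\[
k(n)=\frac{1}{n^2}\sum_{x \in (\ZZ/n\ZZ)^\times}\ \sum_{\xi \in \gb/n\gb} e\Bigl(\frac{xQ(\xi)+x^{-1}-(\xi,\nu)}{n}\Bigr),
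\]
with an additional factor $\overline{\psi}(x)$ if $p=N$. Let $m_p$ be the $p$-part of $m$. We apply the Chinese remainder theorem, and in the $p$-th factor we substitute $(x,\xi) \mapsto (x/m',m'\xi)$ with $m'=m/m_p$. This shows that the $\nu$-th Fourier coefficient of $\xi \mapsto S(Q(\xi);m)$ is $\psi(m/m_N)\prod_p k(m_p)$. Hence
\[
\kappa_m(\nu)=\psi(m/m_N)\prod_{p \mid DN}k(m_p)\prod_{p \nmid DN}\ \sum_{d \mid m_p}\frac{\varepsilon(d)}{d}\,k(m_p/d).
\]
We now use the identity
\begin{equation}\label{square}
xQ(\xi)+x^{-1}-(\xi,\nu)=xQ(\xi-x^{-1}\nu)+x^{-1}(1-Q(\nu)) \qquad (x \in \ZZ_p^\times).
\end{equation}

If $p \nmid D$, then $\sum_\xi e(xQ(\xi)/n)=\varepsilon(n)n$. For $p \neq N$, it follows that $k(n)$ is $\varepsilon(n)/n$ times the Ramanujan sum modulo $n$ at $1-Q(\nu)$. The sum over $d$ is then $\varepsilon(m_p)$ if $Q(\nu) \equiv 1 \bmod m_p$, and $0$ otherwise. For $p=N$, we get instead
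\[
k(n)=\frac{\varepsilon(n)}{n}\sum_{x \bmod n}\psi(x)\,e(x(1-Q(\nu))/n).
\]
This has modulus at most $N^{-1/2}$, and vanishes unless $Q(\nu) \equiv 1 \bmod n/N$.

Finally let $p \mid D$. Squaring the sum over $\xi$ shows that its modulus is at most $n|D|^{1/2}$, so $k(n) \ll 1$. The integral of $e(xQ(\xi)/n)$ over the coset $\gb \otimes \ZZ_p-x^{-1}\nu$ does not change if $x$ is multiplied by $u^2$ with $u \equiv 1 \bmod D$, as one sees by rescaling $\xi$ by $u$. So it depends only on $x$ modulo $4D\ZZ_p$. Averaging the other factor in (\ref{square}) over such a class, we find that $k(n)=0$ unless $4D(1-Q(\nu)) \in n\ZZ_p$.
\end{proof}

Let $\mathcal{H}$ be the set of Hermitian forms $h=(a,\zeta,b) \in \ZZ \times \OO \times \frac14\ZZ$ such that $a>0$ and $|\zeta|^2-ab=\beta^2$. Note that $\mathcal{H}$ does not depend on $N$. For $h \in \mathcal{H}$, put
\[
t_h(z,y)=\frac{a(|z|^2+y^2)-\Tr(z\overline{\zeta})+b}{2\beta y}=\frac{|az-\zeta|^2+a^2y^2-\beta^2}{2\beta ay}.
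\]
This is the hyperbolic sine of the signed distance to the hemisphere with centre $\zeta/a$ and radius $\beta/a$.

\begin{lem}\label{count}
For $Y \geq 2$ and $x=(z,y) \in \HH$, we have
\[
\sum_{h \in \mathcal{H},\ |t_h(x)| \leq Y}\frac{1}{1+t_h(x)^2} \ll Y^{o(1)}+\hgt(x).
\]
The term $\hgt(x)$ may be omitted if $y \geq 1$.
\end{lem}

\begin{proof}
The group $\SL_2(K)$ acts on Hermitian forms, compatibly with $t_h(x)$. By reduction theory we may thus assume that $|z| \ll 1$ and $y \asymp \hgt(x) \gg 1$, provided we let $h$ run through all the forms with $|\zeta|^2-ab=\beta^2$ in a fixed lattice. Let us count those with $|t_h(x)| \leq R$, where $R \geq 1$.

If $a \neq 0$, the second expression for $t_h$ gives $|a|y \ll R$ and $|az-\zeta| \ll R$. So $a$ and $\zeta$ are $O(R)$. When $|\zeta| \neq \beta$, the value of $\zeta$ determines $ab \neq 0$. When $|\zeta|=\beta$, we have $b=0$. There are thus $O(R^{2+o(1)})$ such forms. If $a=0$, there are $O(1)$ choices for $\zeta$ and $O(Ry)$ choices for $b$. Summing over dyadic $R$ gives the bound. If $y \geq 1$ from the start, a translation by $\OO$ is the only reduction needed, and no form with $a=0$ occurs.
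\end{proof}

\begin{pro}\label{pointwise}
For $N^{-1} \leq y \leq N$, we have
\begin{equation}\label{offdiagonal}
\|d(\Phi-\Phi_0)(z,y)\| \ll N^{-1/2+o(1)}.
\end{equation}
For every $x \in \HH$, we have
\begin{equation}\label{global}
\|d\Phi(x)\| \ll N^{-1/20+o(1)}\hgt(Nx)^{2/5}.
\end{equation}
\end{pro}

\begin{proof}
For $\nu \in \gb^*$, let $u_{m,\nu}$ be the harmonic extension to $\HH$ of the characteristic function of the disc with centre $\nu\sqrt{D}/m$ and radius $\beta/m$. It is the convolution of this characteristic function with the Poisson kernel $\pi^{-1}y^2(|z|^2+y^2)^{-2}$. At a frequency of length $k$, this kernel has Fourier transform $V(2\pi ky)$, and the disc of radius $R$ about $0$ has Fourier transform $RJ_1(2\pi Rk)/k$. For the character $e(\langle\xi,\cdot\rangle)$ we have $k=2Q(\xi)^{1/2}/\beta$, and $\gb$ has covolume $\beta^2/(2|D|^{1/2})$. Poisson summation therefore gives
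\[
d\Phi_m=|D|^{-1/2}\sum_{\nu \in \gb^*}\kappa_m(\nu)\,du_{m,\nu}.
\]
If $\kappa_m(\nu) \neq 0$, Lemma \ref{kappa} shows that $a=m/N$ and $\zeta=\nu\sqrt{D}$ are the first two coordinates of a form $h \in \mathcal{H}$. Different pairs $(m,\nu)$ give different forms. Putting $t=t_h(Nx)$, we have
\[
u_{m,\nu}(x)=\frac12\Bigl(1-\frac{t}{\sqrt{1+t^2}}\Bigr), \qquad \|du_{m,\nu}(x)\|=\frac{1}{2(1+t^2)}.
\]

Assume first that $N^{-A} \leq y \leq N^A$ for some constant $A$. The Fourier series of $\Phi_m$, together with $J_1(u) \ll u$ and Weil's bound, gives $\|d\Phi_m\| \ll N^{O(1)}m^{-4/3}$. So the terms with $m>N^{A'}$ contribute $O(1/N)$, for a suitable constant $A'$. For each smaller $m$, the number of $\nu$ with $|t| \leq R$ is $O(1+myR)$. We may therefore also discard the terms with $|t|>N^{A''}$. Lemmas \ref{kappa} and \ref{count} now give (\ref{offdiagonal}), as well as
\[
\|d(\Phi-\Phi_0)(x)\| \ll N^{-1/2+o(1)}\hgt(Nx).
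\]

Next we bound $d\Phi_0$. The character $\varepsilon\psi$ is odd and primitive modulo $|D|N$. Pairing $u$ with $-u$, we see that $\|d\Phi_0\|$ is controlled by sums $y\sum_{d \in \ZZ}\varepsilon\psi(d)\phi(4\pi dy/\beta)e(d\vartheta)$, where $\phi$ is the function $V(|\cdot|)$ or its derivative. The Fourier transform of $V(|\cdot|)$ is a multiple of $(1+4\pi^2s^2)^{-3/2}$. By Poisson summation modulo $|D|N$, these sums are
\[
\ll N^{-1/2}\sum_{n \in \ZZ}\Bigl(1+\frac1y\Bigl|\frac{n}{|D|N}-\vartheta\Bigr|\Bigr)^{-2} \ll N^{-1/2}(1+Ny).
\]
Since $1+Ny \ll \hgt(Nx)$, we have shown that
\begin{equation}\label{compact}
\|d\Phi(x)\| \ll N^{-1/2+o(1)}\hgt(Nx)
\end{equation}
whenever $N^{-A} \leq y \leq N^A$.

We claim that (\ref{compact}) holds for every $x$ with $\hgt(Nx) \leq N$, however small $y$ is. As functions of $Nx$, both sides are invariant under the principal congruence subgroup $\Gamma$ of level $N^2|\gb|$. By reduction theory $Nx=\gamma x_0$, with $\gamma \in \SL_2(\OO)$ and $x_0$ at distance $O(\log N)$ from $(0,1)$. The coset $\Gamma\gamma$ contains a matrix with entries $N^{O(1)}$: lift the bottom row to a small coprime pair, complete it, and adjust by an upper unipotent matrix. So $Nx$ is equivalent under $\Gamma$ to a point at distance $O(\log N)$ from $(0,1)$, and the claim follows.

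Put $H=\hgt(Nx)$. By Lemma \ref{cusp}, we also have $\|d\Phi(x)\| \ll N^{1+o(1)}/H$. This implies (\ref{global}) if $H>N$. If $H \leq N$, we combine it with (\ref{compact}), using
\[
(N^{-1/2}H)^{7/10}(N/H)^{3/10}=N^{-1/20}H^{2/5}. \qedhere
\]
\end{proof}

\section{Proof of the main theorems}

\begin{proof}[Proof of Theorem \ref{moment}]
All the characters $\chi^j$ have conductor $c$. By the assumption on $r$, the integer $M$ of Lemma \ref{orbit} can be chosen to depend only on $K$ and $S$. Put
\[
A_f(v)=\EE_jA(f,\chi^j;v), \qquad \cA(v)=\sum_f w_fA_f(v).
\]
Let $v_0=(Nc^2\log^2N)^{-1}$. Then $v_0^*=\log^2N/|D|$, so by (\ref{afe}) the left-hand side of (\ref{moment formula}) is $\cA(v_0)+O(1/N)$. Write $\Phi_\gb$ for the function $\Phi$ attached to $\gb$. Lemma \ref{period} gives
\begin{equation}\label{geodesics}
\cA(v)=\frac{1}{u_c}\sum_{\sigma \in G_c}\EE_j\chi^j(\sigma) \cdot \frac1c\sum_{t \bmod c}\Phi_{\gb_\sigma}(t\eta_\sigma/c,\beta v).
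\end{equation}
By Lemma \ref{orbit}, only a bounded number of $\sigma$ contribute.

We first compute $\cA(1/N)$. By Lemma \ref{period} again, the contribution of $\Phi_0$ to (\ref{geodesics}) is
\[
\cA_0(v)=\sum_{(d,c)=1}\frac{\varepsilon\psi(d)}{d}\,V(4\pi dv).
\]
The function $(1-V(u))/u$ has bounded variation. Hence the P\'olya--Vinogradov inequality gives $\cA_0(1/N)=L^{(c)}(1,\varepsilon\psi)+O(N^{-1/2+o(1)})$. Both $\cA$ and $\cA_0$ are exponentially small at $v=N/\beta$. Integrating (\ref{offdiagonal}) from there down to $v=1/N$, we get
\begin{equation}\label{start}
\cA(1/N)=L^{(c)}(1,\varepsilon\psi)+O(N^{-1/2+o(1)}).
\end{equation}

It remains to bound $\cA(v_0)-\cA(1/N)$. We differentiate (\ref{geodesics}) and apply (\ref{global}), then (\ref{lipschitz}) and Lemma \ref{nondivergence} with $\theta=N\eta_\sigma$. This gives
\begin{equation}\label{derivative}
v\cA'(v) \ll N^{-1/20+o(1)} \qquad (v_0 \leq v \leq 1/N),
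\end{equation}
uniformly in $c$. Let $Y=N^A$, where $A$ is a large constant. If $c \leq Y^2$, the interval $[v_0,1/N]$ has length $O(\log N)$ for the measure $dv/v$, and we are done.

Assume $c>Y^2$. Let $I=[Y/c,1/Y]$, and let $I^*$ be its image under $v \mapsto v^*$. These are disjoint subintervals of $[v_0,1/N]$. Their complement has length $O(\log N)$, and there we use (\ref{derivative}). For $v \in I$, we split $A_f(v)$ according to whether $\ga$ is ambiguous or not. The first part is given by Lemma \ref{ambiguous}. By Lemma \ref{orbit}, the second part is bounded by the sum in Prop.~\ref{sieve}. So there is a number $Z_f$, independent of $v$, such that
\[
A_f(v)=Z_f+O\bigl(N^{O(1)}Y^{-1/4}+Y^{-2\delta}\bigr)=Z_f+O(1/N) \qquad (v \in I),
\]
provided $A$ is large enough. Thus the values of $A_f$ at the two ends of $I$ differ by $O(1/N)$. Since $W(f,\chi^j)$ does not depend on $j$, we may average (\ref{afe}) over $j$, which gives the same conclusion for $I^*$. As $\sum_f w_f \ll 1$, we obtain $\cA(v_0)-\cA(1/N) \ll N^{-1/20+o(1)}$. Together with (\ref{start}), this proves the theorem.
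\end{proof}

Theorem \ref{moment} will take care of the large primes. For the small ones we need the following analogue of Manin's theorem \cite{manin}.

\begin{pro}\label{primary}
For every prime $\ell$, there is an integer $k$ such that no elliptic curve over $K_\infty$ has a rational point of order $\ell^k$.
\end{pro}

\begin{proof}
By the dimension formula, there is a newform $f$ of weight $2$ whose level $N$ is a power of $\ell$ and whose character $\psi$ is primitive. In this proof the constants may depend on $f$. We claim that the hypothesis of Prop.~\ref{euler} holds for only finitely many characters $\chi$ of $\Gal(K_\infty/K)$.

Let $\chi$ be such a character, of large conductor $c$. Fix an integer $k_1$, large in terms of $N$. Fix an integer $r$ divisible by $2N \cdot \#(\OO/\ell^{k_1}\OO)^\times$ and by the conductor of $\QQ(f) \cap \QQ^{\mathrm{ab}}$. For $j \equiv 1 \bmod r$ prime to the order of $\chi$, the pair $(f,\chi^j)$ is a Galois conjugate of $(f,\chi)$. Hence $L(f,\chi^j)=0$.

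Put $\chi_j=\chi^{j-1}$. We check that there are a divisor $c' \gg c$ of $c$ and an integral ideal $\gn$ of bounded norm, supported above $\ell$ and prime to $c'$, with the following properties. The character $\chi_j$ is the square of a character of $G_{c'}$, the function $a_\chi$ is supported on ideals prime to $c'$, and
\begin{equation}\label{variation}
a_{\chi^j}(\ga)=a_\chi(\ga)\chi_j(\ga), \qquad W(f,\chi^j)=W(f,\chi)\chi_j(\gn).
\end{equation}
If $\ord_\ell c<k_1$, then $\chi^{(j-1)/2}$ is unramified at $\ell$. We take for $c'$ the prime-to-$\ell$ part of $c$, and for $\gn$ the $\ell$-part of the conductor of $\Pi \otimes \chi$; then (\ref{variation}) follows from (\ref{root}). If $\ord_\ell c \geq k_1$, we take $c'=c$ and $\gn=\OO$. Indeed, $\Pi_\gl$ is induced from two characters $\mu$ of conductor dividing $N$. For these we have $W(\mu\chi_\gl)=\mu(b)^{-1}W(\chi_\gl)$, where $b$ is the element such that $\chi_\gl(1+x)$ is the value of the additive character at $bx$, for $x$ of valuation at least half that of the conductor \cite[Lemme 4.16]{deligne}. Replacing $\chi$ by $\chi^j$ multiplies $b$ by $j \equiv 1 \bmod N$, so (\ref{root}) does not change. In both cases $C \asymp c^4$ is independent of $j$.

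Choose once and for all a split prime $p=\gp\overline{\gp}$, outside $S \cup \{\ell\}$, such that $\psi(p) \neq 1$ and $\lambda_f(p) \neq 0$. This is possible by \cite{serre}, because $\psi \notin \{1,\varepsilon\}$. Since $\lambda_f(p)\psi(p)^{-1/2}$ is real, the number $b_p$ in (\ref{twisted Z}) is a nonzero real multiple of $(\psi(p)^{-1/2}+\psi(p)^{1/2}/p)^{-1}$. In particular it is not real.

We write (\ref{afe}) for $\chi^j$ with $v=v^* \asymp 1/c$, multiply it by $\chi_j(\overline{\gp})^i$ with $i \in \{0,1\}$, and average over $j$. In the first sum, the ideal $\ga$ gets the weight $\EE_j\chi_j(\ga\overline{\gp}^i)$. In the sum which is conjugated, it gets the weight $\EE_j\chi_j(\ga\overline{\gn}\gp^i)$. The function $\EE_j\chi_j$ is equal to $1$ on ambiguous ideals. By Lemma \ref{orbit}, it is supported on elements of $G_{c'}$ of bounded order. So Prop.~\ref{sieve}, applied to $c'$ with $\ell,p \in S'$, shows that the non-ambiguous terms tend to $0$ as $c \to \infty$. By Lemma \ref{ambiguous}, we are left with
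\[
Z(\overline{\gp}^i)+W(f,\chi)\overline{Z(\overline{\gn}\gp^i)}=o(1) \qquad (i=0,1).
\]
Put $Z'=W(f,\chi)\overline{Z(\overline{\gn})}$. By (\ref{twisted Z}), these relations become
\[
Z(\OO)+Z'=o(1), \qquad b_pZ(\OO)+\overline{b_p}Z'=o(1).
\]
Since $b_p$ is not real, we get $Z(\OO)=o(1)$. By Lemma \ref{ambiguous} this forces $c$ to be bounded, which proves the claim.

Let $J_f$ be the quotient of $J_1(N)$ attached to $f$. The claim, applied to all the conjugates of $f$, shows that $J_f(K_\infty)$ has finite rank. Since $\overline{f} \neq f$, we have $\dim J_f \geq 2$. The image of $X_1(N)$ generates $J_f$, so it is not a translate of an elliptic curve. By the theorems of Faltings and Raynaud \cite{faltings,raynaud}, it meets any subgroup of finite rank in a finite set. Therefore $X_1(N)(K_\infty)$ is finite, and so is $Y_1(\ell^k)(K_\infty)$ for all large $k$.

If all these finite sets were nonempty, their inverse limit would be nonempty. We would get an elliptic curve $E$ over $K_\infty$ with infinite torsion. This is impossible, because $E(K_\infty) \subset E(K_{p_0})$.
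\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $N$ be a large prime. The group of even characters modulo $N$ is cyclic of order $(N-1)/2$, so it contains a character $\psi$ whose order is $4$ or an odd prime. Since $\varepsilon\psi$ is not real, we have $|L^{(c)}(1,\varepsilon\psi)| \gg 1/\log N$, uniformly in $c$. By Theorem \ref{moment}, there is an $N_0$, depending only on $K$ and $S$, such that for $N>N_0$ the left-hand side of (\ref{moment formula}) is nonzero for every $\chi$. We may assume $N_0 \geq (p_0+1)^2$. By Prop.~\ref{vanishing}, no elliptic curve over $K_\infty$ has a rational point of prime order $N>N_0$.

Applying Prop.~\ref{primary} to the primes $\ell \leq N_0$, we see that the exponent of $E(K_\infty)_{\mathrm{tors}}$ is bounded independently of $E$. The order of this group is at most the square of its exponent, which completes the proof.
\end{proof}

\section*{Concluding remarks and questions}

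We have made no attempt to compute $N_0$ or to optimize the exponent in Theorem \ref{moment}. The constant $B$ itself is not effective, because Prop.~\ref{primary} relies on Faltings's theorem.

One would like to bound the torsion over all extensions of $K_\infty$ of a given degree, as Merel did over $\QQ$. In Prop.~\ref{vanishing}, only the first Fourier coefficient of $f$ plays a role, and this is why one nonvanishing value for each orbit of characters is enough. In higher degree one would need a criterion like Kamienny's, that is, the independence modulo $p_0$ of several coefficients on the space spanned by the forms with $L(f,\chi) \neq 0$. Theorem \ref{moment} does not provide this.

The finiteness of $S$ is used in Lemmas \ref{orbit} and \ref{nondivergence} and in the choice of $p_0$. For the union of all the ring class fields of $K$, there are characters of small order and large conductor, and their Galois orbits are too short for our method. We do not know whether the torsion is uniformly bounded over that field.

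\end{document}
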